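\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\frakh}{\mathfrak{h}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
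\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{large}
\begin{center}
Classification of irreducible modules\\
for the vertex operator algebras $M(1)^G$: arbitrary groups
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\end{large}

\vskip 5ex

\begin{small}
\noindent
\textbf{Abstract}:
Let $G$ be any group of automorphisms of the free bosonic vertex operator algebra $M(1)$ of rank $\ell$, not necessarily finite or reductive. We classify the irreducible admissible $M(1)^G$-modules in terms of equivariant twisted $M(1)$-modules. Twists by the automorphisms fixing $M(1)^G$ suffice exactly when these automorphisms form a reductive group. We also determine the reductive groups for which every irreducible admissible module is ordinary.
\end{small}

\section{Introduction}

This paper concerns the orbifolds of the free bosonic vertex operator algebra $\calh=M(1)$ attached to an $\ell$-dimensional space $\frakh$ with a nondegenerate symmetric form \cite{FLM}. The automorphism group of $\calh$ is the complex orthogonal group $K=O(\frakh)$, and every subgroup $G$ of $K$ gives a vertex operator algebra $\calh^G$. Orbifold theory predicts that the irreducible $\calh^G$-modules are found in the $g$-twisted $\calh$-modules with $g\in G$.

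Dong and Nagatomo confirmed this for $G=\{1,\theta\}$ with $\theta=-1$, first in rank one \cite{DN1} and then in every rank \cite{DN2}. Their theorem has two parts. An irreducible admissible $\calh^+$-module is one of $\calh^\pm$, $M(1,\lambda)$ with $\lambda\ne0$, and $\calh(\theta)^\pm$; and every such module is ordinary. Later work on $\calh^+$ treats fusion rules \cite{ADL}, Whittaker modules \cite{T}, \cite{HY} and tensor structure \cite{ALY}. The classification problem is raised for symmetric groups in \cite{MPS} and for $G=K$ in \cite{L1}. The general theorems of \cite{DRX}, \cite{Mc} and \cite{R} are about finite groups, and they need $C_2$-cofiniteness, which $\calh$ lacks, or a tensor category given in advance. For compact groups the prediction appears in the physics of continuous orbifolds \cite{GS}.

Here we allow $G$ to be any subgroup of $K$. Let $\hat G\supset G$ be the group of all elements of $K$ that fix $\calh^G$ pointwise, and let $X$ be the set of complex points of the algebra $\C[K]^G$. Each $x\in X$ gives a homomorphism $\varepsilon_x:\calh^G\to\calh$. The orbit $K/\hat G\subset X$ accounts for the inclusion and its conjugates, and the other points give degenerations of the inclusion. We prove three results.

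\begin{enumerate}
\item[(1)] Every irreducible admissible $\calh^G$-module is isomorphic to $N^\Gamma$ for a triple $(x,g,N)$ which is unique up to conjugation (Theorem \ref{main}). Here $x\in X$, the element $g\in K$ fixes $x$, $\Gamma$ is the stabilizer of $(x,g)$, and $N$ is a simple $\Gamma$-equivariant $g$-twisted $\calh$-module on which $\calh^G$ acts through $\varepsilon_x$.
\item[(2)] The $g$-twisted modules with $g\in\hat G$ contain all irreducible admissible $\calh^G$-modules if and only if $\hat G$ is reductive (Theorem \ref{reductive}).
\item[(3)] If $G$ is reductive with maximal torus $T$, then all irreducible admissible $\calh^G$-modules are ordinary if and only if $\dim\frakh=\dim\frakh^T+2\dim T$ (Theorem \ref{ordinary}).
\end{enumerate}

The equality in (3) holds for finite groups and for $K$, and it fails for $SO(2)$ acting diagonally on $\C^2\oplus\C^2$. So both parts of the theorem of \cite{DN2} can fail for infinite groups, and (1) covers modules with infinite dimensional weight spaces. Twisted modules are taken in the sense of Bakalov \cite{Ba} (see also \cite{Hu}); they may involve logarithms and need not be graded.

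Statement (1) holds for an irreducible weak module exactly when the module satisfies a regular singularity condition, which we call being Fuchsian. We do not treat the other weak modules. Nor do we list the simple equivariant twisted modules individually; in general that includes the problem of listing simple equivariant modules for Weyl algebras.

We use no presentation of Zhu's algebra. Instead we rebuild the bosonic fields from the $n$-point operators of a Fuchsian module, and obtain the twist as their monodromy. The main difficulty is to prove that an irreducible admissible module is Fuchsian, since its top level may be infinite dimensional. We prove this first for an auxiliary module over a larger field, and then transfer it by a uniform bound on the bosonic modes.

Several ingredients come from earlier work. We use Linshaw's theorem \cite{L2} that $\calh^K$ is strongly finitely generated. Subsection \ref{quadratic} adapts the quasifiniteness argument of Kac and Radul \cite{KR} to the Lie algebra studied by Bloch \cite{Bl}. Regularized $n$-point functions with auxiliary contracted pairs are also used by Riesen \cite{R}. The passage from $G$ to $\C[K]^G$ is the transfer principle of invariant theory \cite{Gr}, and the restriction to an open orbit in Subsection \ref{classification} is in the spirit of \cite{MR}.

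Section 2 introduces families of twisted modules, which we call sectors. In Section 3 we show that Fuchsian modules are equivalent to equivariant sectors. Section 4 proves that irreducible admissible modules are Fuchsian. The three results above are deduced in Section 5.

We write $\N=\{0,1,2,\dots\}$. Reductive groups are Zariski closed and may be disconnected.

\section{Preliminaries}

We first replace $\calh^G$ by an algebra of $K$-invariants. We then define sectors and study their monodromy.

\subsection{The vertex algebras $\calh^G$ and $U_A$}

Let $h_1,\dots,h_\ell$ be an orthonormal basis of $\frakh$, and put $\kappa=\sum_ih_i\otimes h_i$. Let $A$ be a commutative algebra of at most countable dimension on which $K$ acts rationally. We regard $A\otimes\calh$ as a vertex algebra with scalars $A$, and set
\[
U=U_A=(A\otimes\calh)^K,\qquad \calt_n=(A\otimes\frakh^{\otimes n})^K.
\]
The algebra $U$ contains $\calh^K$, and hence the Virasoro element.

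Let $X$ be the set of algebra homomorphisms $A\to\C$. For $x\in X$ we have the homomorphism $\varepsilon_x=x\otimes1:U\to\calh$, and $\varepsilon_{kx}=k\varepsilon_x$ for $k\in K$. Every irreducible $K$-module occurs in a tensor power of $\frakh$. Hence $kx=x$ if and only if $k$ fixes $(x\otimes1)\calt_n$ pointwise for all $n$, and this holds if and only if $k$ fixes $\varepsilon_x(U)$ pointwise.

For a subgroup $G$ of $K$ we take $A=\C[K]^G$, the algebra of regular functions invariant under right translation by $G$. Let $x_0$ be evaluation at $1$. Then $\varepsilon_{x_0}$ identifies $U_A$ with $\calh^G$, and the stabilizer of $x_0$ is $\hat G$. If $\hat G$ is reductive, then $K/\hat G$ is affine and $X=Kx_0$. If $G$ is reductive, then $\hat G=G$.

Weak, admissible and ordinary modules are as in \cite{DLM}. Thus an admissible module is a weak module $M=\bigoplus_{n\in\N}M(n)$ with $M(0)\neq0$ on which the mode $u_n$ has degree $\operatorname{wt}u-n-1$. We often use Dixmier's lemma, which says that an irreducible module of countable dimension has only scalar endomorphisms. It shows that the irreducible admissible modules are the irreducible weak modules on which $L(0)$ is diagonalizable and bounded below.

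Put $\Delta(y)=\prod_{i<j}(y_i-y_j)^2$. For $t=c\otimes a_1\otimes\dots\otimes a_n\in A\otimes\frakh^{\otimes n}$ define
\[
u_t(y_1,\dots,y_n)=\Delta(y)\,c\otimes a_1(y_1)\cdots a_n(y_n)\unit\in(A\otimes\calh)[[y_1,\dots,y_n]],
\]
and extend linearly in $t$. The following facts are immediate from Wick's formula.

\medskip\noindent
(W1) The series $u_t$ is unchanged when the tensor factors and the variables are permuted together, and $L(-1)u_t=\sum_i\partial_{y_i}u_t$.

\noindent
(W2) Let $t'$ be the contraction of $t$ in the positions $i,j$, and let $D_{ij}=\prod_{k\ne i,j}(y_i-y_k)^2(y_j-y_k)^2$. Then $u_t-D_{ij}u_{t'}$ is divisible by $(y_i-y_j)^2$.

\noindent
(W3) The coefficients of the $u_t$ with $t\in\calt_n$, $n\in\N$, span $U$.

\subsection{Twisted modules and sectors}

For a vector space $N$, let $N\{z_1,\dots,z_n\}$ be the space of finite sums of formal series
\[
f\prod_iz_i^{\beta_i}(\log z_i)^{j_i},\qquad f\in N[[z_1,\dots,z_n]],\quad\beta_i\in\C,\quad j_i\in\N.
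\]
The substitution $z_i=z_j$ is defined on this space. So is the monodromy $\tau_i$, which sends $z_i^\beta$ to $e^{2\pi\sqrt{-1}\beta}z_i^\beta$ and $\log z_i$ to $\log z_i+2\pi\sqrt{-1}$. A \textit{field} on $N$ is a linear map $N\to N\{z\}$ involving altogether only finitely many cosets $\beta+\Z$ and finitely many powers of $\log z$.

If $(z_1-z_2)^k[a(z_1),b(z_2)]=0$, the products $a_{(n)}b$ are defined by
\begin{equation}\label{nth}
(z_1-z_2)^ka(z_1)b(z_2)\big|_{z_1=z+y,\,z_2=z}=y^k\sum_n(a_{(n)}b)(z)y^{-n-1}.
\end{equation}
By \cite[Section 3.4]{Ba}, mutually local fields generate a vertex algebra under these products, and the monodromy $\tau$ respects them. A \textit{$g$-twisted $\calh$-module} is a space $N$ with a homomorphism $Y$ from $\calh$ to such a vertex algebra, subject to $\tau Y(v,z)=Y(gv,z)$ \cite[Section 4.1]{Ba}.

A \textit{sector} over $A$ is an $A$-module $N$ with $A$-linear fields $a(z)$, depending linearly on $a\in\frakh$, which satisfy (S1)--(S3) below. For $t=c\otimes a_1\otimes\dots\otimes a_n$ we write
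\[
P_t(z_1,\dots,z_n)=\Delta(z)\,c\,a_1(z_1)\cdots a_n(z_n).
\]

\noindent
(S1) $(z_1-z_2)^2[a(z_1),b(z_2)]=0$. Consequently $P_t$ is symmetric as in (W1) and maps $N$ to $N\{z_1,\dots,z_n\}$.

\noindent
(S2) The series $P_{a\otimes b}-\ip ab$ and its $z_1$-derivative vanish at $z_1=z_2$.

\noindent
(S3) $\tau_1\cdots\tau_nP_t=P_t$ for all $t\in\calt_n$.

\medskip
A subsector is a subspace stable under $A$ and under the coefficients of the fields. A sector is \textit{equivariant} if it has a rational $K$-action, compatible with that on $A$, such that $ka(z)k^{-1}=(ka)(z)$.

By (S1) and (S2) the fields $a(z)$ satisfy the defining relations of $\calh$. They therefore extend to a homomorphism $Y$ from $A\otimes\calh$ to a vertex algebra of fields. Induction on $n$ with (\ref{nth}) gives
\begin{equation}\label{YP}
Y(u_t(y_1,\dots,y_n),z)=P_t(z+y_1,\dots,z+y_n).
\end{equation}
By (S3) and (W3), the fields of $U$ involve only integral powers of $z$ and no logarithms. So every sector $N$ is a weak $U$-module, and $N^K$ is a submodule if $N$ is equivariant. If $gx=x$, a $g$-twisted module is the same as a sector on which $A$ acts through $x$ and $\tau a(z)=(ga)(z)$. In this case $U$ acts through $\varepsilon_x$.

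\subsection{The monodromy of a sector}

In this subsection $N$ is a sector.

\begin{lemma}\label{injective}
If $t_j\in\frakh^{\otimes n}$ are linearly independent and $\sum_jP_{t_j}v_j=0$ with $v_j\in N$, then all $v_j$ are zero.
\end{lemma}
\begin{proof}
After cancelling $\Delta$ and taking coefficients in $z_2,\dots,z_n$, induction reduces the claim to a relation $\sum_ih_i(z)v_i=0$. Apply $(w-z)^2h_k(w)$ and put $w=z$. By (S2) we get $v_k=0$.
\end{proof}

\begin{lemma}\label{monodromy}
There is a commutative algebra $\calc$ of operators on $N$, containing the image of $A$ and commuting with the fields, and an orthogonal $\calc$-linear transformation $g$ of $\calc\otimes\frakh$, such that
\[
\tau a(z)=(ga)(z)\quad(a\in\frakh),\qquad gt=t\quad(t\in\calt_n).
\]
The entries of $g$ preserve every subsector.
\end{lemma}
\begin{proof}
Put $C_{b,a}(w)=(\tau_2P_{b\otimes a})(w,w)$. Since $\kappa\in\calt_2$, condition (S3) gives $\tau_1\tau_2\tau_3P_{\kappa\otimes a}=\tau_3P_{\kappa\otimes a}$. Evaluate this at $(z,w,w)$, use (S2), and cancel $(z-w)^4$. We obtain
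\[
\tau a(z)=\sum_ih_i(z)C_{h_i,a}(w).
\]
Applying $(z'-z)^2b(z')$ and putting $z'=z$ gives $C_{b,a}(z)=C_{b,a}(w)$. Thus $C_{b,a}$ is a constant operator. By (S1) we have $(z-w)^4[a'(z),C_{b,a}]=0$, so $C_{b,a}$ commutes with the fields.

On any given vector, $C_{b,a}$ acts as a finite sum of products of coefficients of fields. Hence these operators commute with one another and with $A$, and they preserve subsectors. Let $\calc$ be generated by them and $A$, and put $ga=\sum_iC_{h_i,a}h_i$. Applying $\tau_1\tau_2$ to (S2) gives $\ip{ga}{gb}=\ip ab$. Finally, (S3) says that $P_{gt-t}=0$, so $gt=t$ by Lemma \ref{injective}.
\end{proof}

Through $A$ and $g$, every sector is thus a module for $\calo=A\otimes\C[K]$. This structure is compatible with morphisms. On an equivariant sector it is compatible with $K$, which acts on $\C[K]$ by conjugation.

A nonzero polynomial in $\tau$ kills all the fields $a(z)$, so the same polynomial kills $g$. We can therefore write $\calc\otimes\frakh=\bigoplus_{\alpha\in\C/\Z}E_\alpha$, with $g=e^{-2\pi\sqrt{-1}(\alpha+\nu)}$ on $E_\alpha$, where $\nu$ is a nilpotent, skew polynomial in $g$. The projective $\calc$-modules $E_\alpha$ and $E_{-\alpha}$ are dual. For $a\in E_\alpha$ the field $(z^{\alpha+\nu}a)(z)$ is $\tau$-invariant, and so
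\[
a(z)=\sum_{\beta\in\alpha+\Z}(z^{-\nu}a)_\beta\,z^{-\beta-1},\qquad z^{-\nu}=e^{-\nu\log z}.
\]
By (S2), the product of $(z^{\alpha+\nu}a)(z)$ and $(w^{\beta+\nu}b)(w)$ has the same singular part as $\ip{z^{\alpha+\nu}a}{w^{\beta+\nu}b}(z-w)^{-2}$. Taking residues gives the twisted Heisenberg relations
\begin{equation}\label{heis}
[a_\alpha,b_\beta]=\delta_{\alpha+\beta,0}\ip{(\alpha+\nu)a}{b}\qquad(a\in E_\alpha,\ b\in E_\beta).
\end{equation}
Conversely, for $g\in K$, a representation of (\ref{heis}) in which each vector is killed by all $a_\alpha$ with $\re\alpha\gg0$ is a $g$-twisted module \cite[Section 6]{Ba}.

The bound in the next lemma does not depend on the vector $v$.

\begin{lemma}\label{uniform}
Suppose that $N$ is generated by one vector, and let $d_0\in\N$. There is a constant $c$ with the following property. If $v\in N$ and $P_\kappa v$ has no terms of total degree less than $-d_0$, then $a_\alpha v=0$ whenever $\re\alpha>c$. In particular, all exponents in every $P_tv$ have real part at least $-c-1$.
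\end{lemma}
\begin{proof}
Choose $c_0>0$ such that the $a_\beta$ with $\re\beta>c_0$ kill the generator. By (\ref{heis}) they act locally nilpotently on $N$. Put $c=c_0+d_0+\ell$ and let $\re\alpha>c$.

It suffices to prove $a_\alpha v=0$ after localizing at each maximal ideal of $\calc$. So we may assume that $E_\alpha$ and $E_{-\alpha}$ have dual bases $e_i$ and $f_i$, where $1\le i\le r\le\ell$. For $k>d_0$, the coefficient of $z_1^{\alpha-k-1}z_2^{-\alpha-1}$ in $\sum_ih_i(z_1)h_i(z_2)v$ is zero by hypothesis. Thus
\[
\sum_{i=1}^ry_{ik}\,(e_i)_\alpha v=0,\qquad y_{ik}=(f_i)_{k-\alpha},\qquad d_0<k\le d_0+r.
\]
The $y_{ik}$ commute, so $\det(y_{ik})$ kills each $(e_i)_\alpha v$ by Cramer's rule.

The operators $\partial_{ik}=((\alpha-k+\nu)^{-1}e_i)_{\alpha-k}$ commute, are locally nilpotent, and satisfy $[\partial_{ik},y_{jl}]=\delta_{ij}\delta_{kl}$. By the algebraic Stone--von Neumann theorem the localized module is free over $\C[y_{ik}]$. Hence $(e_i)_\alpha v=0$. The last assertion follows from the symmetry of $P_t$.
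\end{proof}

\section{Fuchsian modules}

In this section we characterize the weak $U$-modules that come from sectors. The criterion involves only the action of $\calh^K$.

\subsection{The $n$-point operators}

Let $M$ be a weak $U$-module and let $t\in\calt_n$. With $z_i=ze^{s_i}$, put
\[
\Phi_t(z;s)=Y_M(u_t(z_1-z,\dots,z_n-z),z)=\sum_{d\in\Z}\Phi_t^d(s)z^d.
\]
This operator maps $M$ to $M((z))[[s_1,\dots,s_n]]$. By (W1),
\begin{equation}\label{homog}
(\partial_{s_1}+\dots+\partial_{s_n})\Phi^d_t=d\,\Phi^d_t.
\end{equation}
On a sector, $\Phi_t(z;s)=P_t(z_1,\dots,z_n)$ by (\ref{YP}). On an admissible module, $\Phi^d_\kappa$ has degree $d$.

\begin{lemma}\label{product}
{\rm(i)} Let $t\in\calt_n$, $t'\in\calt_k$ and $w_j=we^{r_j}$. Then
\[
\prod_{i,j}(z_i-w_j)^2\,\Phi_t(z;s)\Phi_{t'}(w;r)=\prod_{i,j}(z_i-w_j)^2\,\Phi_{t'}(w;r)\Phi_t(z;s),
\]
and the value of this series at $w=z$ is $\Phi_{t\otimes t'}(z;s,r)$.

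\noindent
{\rm(ii)} For $u\in U$ and large $k$, we have $(z_1-w)^k(z_2-w)^k[\Phi_\kappa(z;s),Y_M(u,w)]=0$.
\end{lemma}
\begin{proof}
Suppose that a finite sum $v(y)=\sum_if_i(y)Y(u^i,y)v^i$, with polynomials $f_i$, lies in $U[[y]]$. Multiply the Jacobi identity for $u^i,v^i$ by $f_i(y)$ and sum over $i$. Taking $\operatorname{Res}_y$ shows that $\sum_if_i(z-w)Y_M(u^i,z)Y_M(v^i,w)$ is unchanged when the order of the operators is reversed. Taking $\operatorname{Res}_yy^{-1}$ then shows that its value at $z=w$ is $Y_M(v(0),w)$.

For (i), apply this to each coefficient, with respect to the $y_i$ and $y_j'$, of the identity
\[
\prod_{i,j}(y+y_i-y_j')^2\,Y(u_t(y_1,\dots,y_n),y)u_{t'}(y')=u_{t\otimes t'}(y+y_1,\dots,y+y_n,y').
\]
For (ii), apply it to $(y+y_1)^k(y+y_2)^kY(u_\kappa(y_1,y_2),y)u$, which is a power series for large $k$.
\end{proof}

\subsection{A finiteness condition}

Let $R$ be a commutative algebra acting on $M$ by $U$-endomorphisms, and let $q\in R[\alpha]$ be monic. For integers $c\le c'$ put
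\[
q_{c,c'}(\alpha)=\prod_{j=c}^{c'}q(\alpha-j).
\]
Consider series $\sum_d\Psi^dz^d$ whose coefficients are $M$-valued power series in $s_i$ and other variables. We call such a series \textit{$(q,c)$-finite in $s_i$} if $\Psi^d=0$ for $d\ll0$, and each $\Psi^d$ is killed by $q_{c,c'}(\partial_{s_i})$ for some $c'$ depending on $d$. This property is preserved by sums, by $R$, by the modes of $U$, and by multiplication by $z^{\pm1}$, $e^{s_i}$ or a power series in the other variables. Multiplication by $e^{-s_i}$ replaces $c$ by $c-1$.

A vector $m$ is \textit{$q$-finite} if $\Phi_\kappa m$ is $(q,c)$-finite in $s_1$ for some $c$. We call $M$ \textit{Fuchsian} if there is a monic $q\in\C[\alpha]$ for which every vector of $M$ is $q$-finite. Sectors are Fuchsian, and so are subquotients of Fuchsian modules.

\begin{lemma}\label{propagate}
{\rm(i)} The $q$-finite vectors form an $R$-stable $U$-submodule.

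\noindent
{\rm(ii)} If $\Phi_\kappa m$ is $(q,c)$-finite in $s_1$, then $\Phi_tm$ is $(q,c)$-finite in each variable, for every $n$ and every $t\in\calt_n$.
\end{lemma}
\begin{proof}
(i) Apply Lemma \ref{product} (ii) to a $q$-finite vector $m$, and expand $(z_1-w)^{-k}(z_2-w)^{-k}$ in nonnegative powers of $w$. This expresses each $\Phi_\kappa u_jm$ as a finite linear combination of series $z_1^az_2^b\,u_i\Phi_\kappa m$ with $a,b\in\Z$. So $u_jm$ is $q$-finite.

(ii) Put $t_k=\kappa^{\otimes k}\otimes t$, with variables $s_1,s_1',\dots,s_k,s_k',r_1,\dots,r_n$. We claim that each Taylor coefficient in $r$ of $\Phi_{t_k}m$ has powers of $z$ bounded below and is $(q,c)$-finite in each of $s_1,\dots,s_k$. For $k=0$ this is the truncation axiom.

For $k>0$, apply Lemma \ref{product} (i) to $\kappa$ and $t_{k-1}$, evaluate on $m$, and take a Taylor coefficient in $r$. The side on which $\Phi_{t_{k-1}}$ acts first shows, by induction, that the powers of $w$ are bounded below. The other side shows that the powers of $z$ are bounded below, and that every coefficient is killed by some $q_{c,c'}(\partial_{s_1})$. Putting $w=z$ therefore involves only finite sums. This proves the claim for $s_1$, and symmetry gives it for the other $s_i$.

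Now take $k=n$ and put $w_j=ze^{r_j}$. By (W2),
\[
\Phi_{t_n}\big|_{s'=r}=f\,\Phi_t(z;s),\qquad f=\prod_{i,j}(z_i-w_j)^4\prod_{i<j}(w_i-w_j)^8.
\]
The homogeneous polynomial $f$ contains a monomial $w^\mu$ in the $w_j$ alone, and $\partial_w^\mu f$ is a nonzero constant. The operator $w^\mu\partial_w^\mu$ is a polynomial in the $\partial_{r_j}$. Applying it and putting $r=0$ expresses $z^{|\mu|}\Phi_t$ as a finite linear combination of Taylor coefficients of $\Phi_{t_n}$ in $(s',r)$. The claim now gives (ii).
\end{proof}

Let $M$ be Fuchsian. By the lemma, $\Phi^d_t(s)m$ is an exponential polynomial. Its exponents in each variable lie in $\{\text{roots of }q\}+c+\N$, with $c$ independent of $t$ and $d$, and its polynomial factors have degree less than $\deg q$ in each variable. We may therefore define
\[
Q_t(z_1,\dots,z_n)m=\sum_d\Phi_t^d(\log z_1,\dots,\log z_n)m\in M\{z_1,\dots,z_n\}.
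\]
By (\ref{homog}), $Q_t$ is invariant under $\tau_1\cdots\tau_n$, and the substitution $z_i=ze^{s_i}$ gives back $\Phi_t$. This substitution is injective on $M\{z_1,\dots,z_n\}$, so $Q_t=P_t$ on a sector.

By (W1), $Q_t$ is symmetric. By (W2), the series $Q_t-D_{ij}Q_{t'}$ and its $z_i$-derivative vanish at $z_i=z_j$. Comparing homogeneous components in Lemma \ref{product} (i) gives
\begin{equation}\label{Qproduct}
Q_{t\otimes t'}(z,w)=\prod_{i,j}(z_i-w_j)^2\,Q_t(z)Q_{t'}(w)\qquad(t\in\calt_n,\ t'\in\calt_k).
\end{equation}

\subsection{Reconstruction of the bosonic fields}

\begin{theorem}\label{equivalence}
The functor $N\mapsto N^K$ is an equivalence from the category of equivariant sectors over $A$ to the category of Fuchsian $U_A$-modules.
\end{theorem}
\begin{proof}
Let $\calf$ be the free associative algebra over $A$ on symbols $a[e]$, linear in $a\in\frakh$, where $e$ runs through the monomials $z^\beta(\log z)^j$. Put $a(z)=\sum_ea[e]\,e$. The group $K$ acts rationally on $\calf$, and $\calf^K$ is the direct sum of one copy $\calt_n[e_1,\dots,e_n]$ of $\calt_n$ for each finite sequence of monomials.

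Let $M$ be Fuchsian. In $\Delta^{-1}$ we expand $(z_i-z_j)^{-2}$, for $i<j$, in nonnegative powers of $z_j$. Let $t[e_1,\dots,e_n]$ act on $M$ as the coefficient of $e_1(z_1)\cdots e_n(z_n)$ in $\Delta^{-1}Q_t$. By (\ref{Qproduct}) this is a representation of $\calf^K$.

Write $v\mapsto v^\natural$ for the projection onto $K$-invariants. We have $(\calf\otimes_{\calf^K}M)^K=M$. The subspace
\[
\mathcal R=\{v\in\calf\otimes_{\calf^K}M\mid(fv)^\natural=0\text{ for all }f\in\calf\}
\]
is the largest $K$-stable $\calf$-submodule without nonzero invariants. Put $\widetilde M=(\calf\otimes_{\calf^K}M)/\mathcal R$. This is functorial in $M$, and $\widetilde M^K=M$. For $m\in M$ and $t=c\otimes a_1\otimes\dots\otimes a_n$ we have
\begin{equation}\label{correlator}
\bigl(c\,a_1(z_1)\cdots a_n(z_n)m\bigr)^\natural=\Delta^{-1}Q_{t^\natural}(z_1,\dots,z_n)m.
\end{equation}
By construction, a relation among the $a(z)$ holds on $\widetilde M$ if it holds when inserted in every position of every expression (\ref{correlator}). We use this to check that $\widetilde M$ is a sector.

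Only finitely many cosets of exponents and powers of logarithms occur in (\ref{correlator}). In every term, the real part of the sum of the exponents of the last $k$ variables is bounded below by a constant depending only on $k$ and $m$. Indeed this is so for $Q_{t^\natural}m$ by Lemma \ref{propagate} (ii), and $\Delta^{-1}$ contributes at least $-k(k-1)$. Fixing the exponents of the last $k-1$ variables, we see that $a(z)$ is a field on $\widetilde M$.

Condition (S1) follows from the symmetry of $Q_t$, since the expansion of $(z_i-z_{i+1})^2\Delta^{-1}$ is symmetric in $z_i$ and $z_{i+1}$. Condition (S2) follows from the vanishing property of $Q_t-D_{i,i+1}Q_{t'}$, since contraction commutes with $\natural$. For (S3), let $t$ be invariant and let $t'$ be the tensor formed by the other positions. Then $(t\otimes t')^\natural=t\otimes t'^\natural$. By (\ref{Qproduct}), $Q_{t\otimes t'^\natural}$ is invariant under simultaneous monodromy in the variables of $t$, as required.

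Thus $\widetilde M$ is an equivariant sector. By (\ref{correlator}) we have $P_t=Q_t$ on $M$ for $t\in\calt_n$. Hence, by (W3), the resulting $U$-action on $\widetilde M^K=M$ is the original one.

We next show that a nonzero equivariant sector $N$ has nonzero invariants. For some $n$ there is a nonzero invariant $\sum_jt_j\otimes v_j\in\frakh^{\otimes n}\otimes N$. The coefficients of $\sum_jP_{t_j}v_j$ are invariant, and by Lemma \ref{injective} they are not all zero.

Finally, let $N$ be an equivariant sector and let $M=N^K$. The natural map $\calf\otimes_{\calf^K}M\to N$ is bijective on invariants, so its kernel lies in $\mathcal R$. Its cokernel and the image of $\mathcal R$ are equivariant sectors without nonzero invariants, so they are zero. Hence $\widetilde M\simeq N$ naturally.
\end{proof}

\section{Irreducible admissible modules}

In this section we prove that irreducible admissible modules are Fuchsian. We begin with the operators contained in $\Phi_\kappa$.

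\subsection{The quadratic operators}\label{quadratic}

We have $u_\kappa=\ell\unit+(y_1-y_2)^2\omega(y_1,y_2)$, where
\[
\omega(y_1,y_2)=\sum_{j,k\ge0}\sum_ih_i(-j-1)h_i(-k-1)\unit\,y_1^jy_2^k.
\]
We call the coefficients of this series the \textit{quadratic vectors}. On a weak module $M$, define linear maps $J_d:\C[\alpha]\to\End M$, applied coefficientwise in $s$, by
\[
z_1z_2\,Y_M(\omega(z_1-z,z_2-z),z)=\sum_{d\in\Z}J_d\bigl(e^{-\alpha s_1-(d-\alpha)s_2}\bigr)z^{-d}.
\]
This is possible by translation covariance, as in (\ref{homog}). Then
\begin{equation}\label{PhiJ}
\Phi_\kappa=\ell+(e^{s_1-s_2}-2+e^{s_2-s_1})\sum_dJ_d\bigl(e^{-\alpha s_1-(d-\alpha)s_2}\bigr)z^{-d}.
\end{equation}
The $J_d(p)$ and the modes of degree $-d$ of quadratic vectors are linear combinations of one another, with coefficients independent of $M$. Call $p$ \textit{$d$-symmetric} if $p(\alpha)=p(d-\alpha)$. The operator $J_d(p)$ depends only on the $d$-symmetric part of $p$.

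If $p$ is $d$-symmetric and $r$ is $e$-symmetric, then
\begin{equation}\label{JJ}
[J_d(p),J_e(r)]=-4J_{d+e}\bigl((\alpha-d)p(\alpha)r(\alpha-d)\bigr)+\text{a scalar},
\end{equation}
and the scalar is zero unless $d+e=0$ and $|d|\ge2$. To see this, take first the module $\calh$. There $J_d(p)=\sum_{i,n}p(n)\,{:}h_i(n)h_i(d-n){:}$, so that
\[
[J_d(p),h_i(n)]=-2n\,p(n+d)\,h_i(n+d).
\]
This gives (\ref{JJ}) on $\calh$; for the scalar, note that $J_0$ and $J_{\pm1}$ kill $\unit$. On an arbitrary module, the commutator formula shows that the difference of the two sides of (\ref{JJ}) is $J_{d+e}(f)+c$, where the symmetric polynomial $f$ and the scalar $c$ do not depend on the module. Its vanishing on $\calh$ forces $f=0$ and $c=0$.

If $R$ acts on $M$ as in Section 3, we extend $J_d$ linearly to $R[\alpha]$.

\begin{lemma}\label{quasifinite}
Suppose that $J_d(p)m=0$ and $J_0(p)m\in Rm$ for all $d>0$ and all $p$. Suppose also that $J_{-1}(f)m=0$ for a monic $(-1)$-symmetric $f\in R[\alpha]$. Then $m$ is $q$-finite for some monic $q\in R[\alpha]$.
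\end{lemma}
\begin{proof}
For $d<0$, let $I_d\subset R[\alpha]$ be the ideal generated by the $d$-symmetric polynomials $p$ with $J_d(p)m=0$. For such a $p$, commuting with $J_0(\alpha^{2k})$ gives $J_d(\alpha^{2k+1}p)m=0$. Since $d\ne0$, the $d$-symmetric part of $\alpha^{2k+1}$ has degree exactly $2k$. These parts therefore span all $d$-symmetric polynomials, and $J_d(I_d)m=0$.

Let $r$ be one of the generators of $I_d$. Put $\beta=d-1-\alpha$ and $\psi(\alpha)=(\alpha+1)f(\alpha)r(\alpha+1)$. The commutators of $J_d(r)$ with $J_{-1}(f)$ and with $J_{-1}(\alpha(\alpha+1)f)$ kill $m$. By (\ref{JJ}), $I_{d-1}$ thus contains
\[
\psi(\alpha)+\psi(\beta)\quad\text{and}\quad\alpha(\alpha+1)\psi(\alpha)+\beta(\beta+1)\psi(\beta).
\]
Eliminating $\psi(\beta)$ gives $d(\alpha-\beta)\psi(\alpha)\in I_{d-1}$. Hence
\[
(2\alpha-d+1)(\alpha+1)f(\alpha)r(\alpha+1)\in I_{d-1}\qquad\text{for all }r\in I_d.
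\]
By induction on $k\ge1$, the ideal $I_{-k}$ contains
\[
\prod_{j=0}^{k-1}f(\alpha+j)\prod_{j=1}^{k-1}(\alpha+j)\prod_{j=0}^{k-2}\Bigl(\alpha+\frac{k+j}2\Bigr).
\]
Define a monic $q$ by $q(-\alpha)=\pm\alpha^2(\alpha+\frac12)f(\alpha)$. The displayed polynomial divides $q_{0,k}(-\alpha)$. By (\ref{PhiJ}), $\Phi_\kappa^km$ is therefore killed by $q_{-1,k+1}(\partial_{s_1})$ for $k>0$. For $k<0$ it is zero.

It remains to treat $\Phi_\kappa^0m$. Put $\delta p(\alpha)=p(\alpha+1)-2p(\alpha)+p(\alpha-1)$, so that
\[
\Phi^0_\kappa m=\ell m+J_0\bigl(\delta e^{-\alpha(s_1-s_2)}\bigr)m.
\]
Since $f(\alpha-1)=f(-\alpha)$, the polynomial $p_0=\alpha^2f(\alpha)f(\alpha-1)$ is even. We claim that $J_0(\delta p)m=0$ for every multiple $p$ of $p_0$. This is clear if $p$ is odd. If $p$ is even, put
\[
\chi(\alpha)=\frac{p(\alpha)}{\alpha}-\frac{p(\alpha-1)}{\alpha-1}.
\]
Then $\chi(\alpha)=\chi_1(\alpha)f(\alpha-1)$ with $\chi_1$ a $1$-symmetric polynomial, and the even part of $(\alpha-1)\chi$ is $-\frac12\delta p$. Therefore
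\[
0=[J_1(\chi_1),J_{-1}(f)]m=2J_0(\delta p)m,
\]
as claimed. It follows that $p_0(-\partial_{s_1})$ kills $\Phi_\kappa^0m$, and hence so does $q_{-1,0}(\partial_{s_1})$.
\end{proof}

\subsection{The top level}

The vertex algebra $\calh^K$ is strongly generated by the quadratic vectors \cite{L1}, and it is strongly finitely generated \cite{L2}. Hence finitely many quadratic vectors strongly generate it.

\begin{theorem}\label{fuchsian}
Every irreducible admissible $U_A$-module is Fuchsian.
\end{theorem}
\begin{proof}
Let $M$ be such a module. Let $\calu=\bigoplus_d\calu_d\subset\End M$ be the graded algebra generated by the modes of $U$, and let $B$ be the image of $\calu_0$ in $\End M(0)$. Then $M(0)$ is a simple $B$-module of countable dimension. By Dixmier's lemma and the density theorem, $B$ is dense in $\End_\C M(0)$.

\textit{Step 1: finiteness over a commutative ring.}
Let $\iota:M(0)\to M$ be the inclusion. The space $\calu\iota\subset\Hom(M(0),M)$ is an admissible $U$-module with top level $B$, and $B$ acts on it from the right by $U$-endomorphisms. Let $Z\subset B$ be the algebra generated by the $J_0(p)$. It is commutative by (\ref{JJ}).

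Consider the $\calh^K$-submodule generated by $\iota$. It is spanned by monomials in the modes of finitely many quadratic vectors, applied to $\iota$. Reordering such a monomial produces terms in which the vectors have smaller total weight. So we may assume that the modes of negative degree act first, followed by those of degree zero.

It follows that $Z$ is finitely generated, and that the degree one part of this submodule is a finitely generated right $Z$-module. The same is then true of the $Z$-span of the vectors $J_{-1}(\alpha^k(\alpha+1)^k)\iota$. Hence $J_{-1}(f)\iota=0$ for a monic $(-1)$-symmetric $f\in Z[\alpha]$. By Lemmas \ref{quasifinite} and \ref{propagate} with $R=Z$, all vectors of $\calu\iota$ are $q$-finite for one monic $q\in Z[\alpha]$.

\textit{Step 2: a uniform equation over a field.}
Choose $0\ne b\in B$ whose right annihilator $\mathfrak p$ in $Z$ is maximal among such annihilators. Then $\mathfrak p$ is prime and $BbZ$ is torsion free over $Z/\mathfrak p$. Let $F$ be an algebraic closure of the fraction field of $Z/\mathfrak p$, and put
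\[
M'=\calu bZ\otimes_{Z/\mathfrak p}F.
\]
This is an admissible $U\otimes F$-module generated by $b$, and $Bb$ embeds in $M'(0)$. All its vectors are $\bar q$-finite, where $\bar q$ is the image of $q$ in $F[\alpha]$.

The field $F$ is algebraically closed of characteristic zero and has the cardinality of $\C$, so it is isomorphic to $\C$ as an abstract field. Under such an isomorphism, $U\otimes F$ becomes the algebra $U_{A\otimes F}$ and $M'$ becomes a Fuchsian module. The sector $\widetilde{M'}$ of Theorem \ref{equivalence} is generated by $b$. By Lemma \ref{uniform} with $d_0=0$, the exponents of both variables in $Q_\kappa v$ are bounded below uniformly for $v\in M'(0)$.

Put $q'=\bar q^{\,\deg q}$. We conclude that there is an integer $c$, and for each $d$ an integer $c'$, such that
\begin{equation}\label{ode}
q'_{c,c'}(\partial_{s_1})\Phi^d_\kappa(s)\,v=0\qquad\text{for all }v\in M'(0).
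\end{equation}
This statement makes no reference to the abstract isomorphism. From now on, $\C$ is again the original subfield of $F$.

\textit{Step 3: $B\otimes_\C F$ acts faithfully on $M'(0)$.}
We use a standard argument for centrally closed algebras (cf.~\cite{Ma}). Suppose that the annihilator contains a nonzero element, and choose one, $\sum_{i=1}^nb_i\otimes\lambda_i$, with $n$ minimal. Minimality gives $b_ib'b_1=b_1b'b_i$ for all $b'\in B$.

Choose $m\in M(0)$ with $b_1m\ne0$. If $b_im$ and $b_1m$ were linearly independent, density would give $b'$ with $b'b_1m=0$ and $b'b_im=m$, and then $b_1m=0$. So $b_im=\mu_ib_1m$ with $\mu_i\in\C$. It follows that $b_i=\mu_ib_1$ on $Bb_1m=M(0)$, and hence $n=1$. But then $b_1Bb=0$, which is impossible because $BbM(0)=M(0)$.

\textit{Step 4: descent to $M$.}
Let $\varphi\in\calu_d\otimes F$ be a Taylor coefficient of the operator in (\ref{ode}). The elements of $\calu_{-d}\,\varphi$ kill $M'(0)$, so by Step 3 they kill $M(0)\otimes F$. Since $M$ is irreducible, $\calu_{-d}$ kills no nonzero vector of $M(d)\otimes F$. Thus (\ref{ode}) also holds for every $v\in M(0)$.

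For such a $v$, the minimal polynomial of $\partial_{s_1}$ on $\Phi_\kappa^dv$ has complex coefficients and divides $q'_{c,c'}$. It therefore divides $q''_{c,c'}$, where $q''\in\C[\alpha]$ is the product of those linear factors of $q'$ whose roots lie in $\C$. So the vectors of $M(0)$ are $q''$-finite, and $M$ is Fuchsian by Lemma \ref{propagate} (i).
\end{proof}

\section{Classification of irreducible modules for $\calh^G$}

We now take $A=\C[K]^G$, where $G$ is any subgroup of $K$, so that $U=\calh^G$. We first prove the classification. We then decide when the twists by $\hat G$ suffice, and when all the modules are ordinary.

\subsection{The classification result}\label{classification}

Let $x\in X$ and $g\in K$ satisfy $gx=x$, and put
\[
\Gamma=\{k\in K\mid kx=x,\ kg=gk\}.
\]
A $g$-twisted module $N$ is \textit{$\Gamma$-equivariant} if it has a rational $\Gamma$-action with $\gamma a(z)\gamma^{-1}=(\gamma a)(z)$. It is \textit{simple} if it is nonzero and its only $\Gamma$-stable submodules are $0$ and $N$. In that case we call $(x,g,N)$ a \textit{triple}. The group $K$ acts on isomorphism classes of triples by conjugation. The algebra $\calh^G$ acts on $N^\Gamma$ through $\varepsilon_x$.

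For an equivariant $N$, let $\Ind N$ consist of the $\phi\in\C[K]\otimes N$ with $\phi(k\gamma)=\gamma^{-1}\phi(k)$ for all $\gamma\in\Gamma$. This is an equivariant sector, with $K$ acting by left translation and
\[
(c\phi)(k)=(kx)(c)\,\phi(k),\qquad(a(z)\phi)(k)=(k^{-1}a)(z)\,\phi(k).
\]
An element $f\in\calo$ acts on it as multiplication by the function $k\mapsto f(kx,kgk^{-1})$, and $(\Ind N)^K=N^\Gamma$.

\begin{theorem}\label{main}
Let $G$ be any subgroup of $O(\frakh)$.

\noindent
{\rm(i)} Every irreducible admissible $\calh^G$-module is isomorphic to $N^\Gamma$ for a triple $(x,g,N)$, which is unique up to conjugation. The module also embeds in an irreducible $g$-twisted $\calh$-module on which $\calh^G$ acts through $\varepsilon_x$.

\noindent
{\rm(ii)} The same conclusions hold for an irreducible weak $\calh^G$-module if and only if it is Fuchsian.

\noindent
{\rm(iii)} If the $K$-orbit of $(x,g)$ is closed in $X\times K$, then $N^\Gamma$ is irreducible for every triple $(x,g,N)$. This applies when $\hat G$ is reductive and $g$ is semisimple.
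\end{theorem}
\begin{proof}
Submodules of twisted modules are Fuchsian. In view of Theorem \ref{fuchsian}, for (i) and (ii) it is enough to consider an irreducible Fuchsian module $M$.

By Theorem \ref{equivalence}, $\widetilde M$ is a simple equivariant sector. Any nonzero $m\in M$ generates it as a sector. So $\widetilde M$ has an irreducible quotient sector $N_1$, not necessarily equivariant, and $M$ embeds in $N_1$. By Dixmier's lemma, $\calo$ acts on $N_1$ through a point $y=(x,g)$. By Lemma \ref{monodromy} we have $gx=x$, and $N_1$ is an irreducible $g$-twisted module.

Let $\mathfrak m_y\subset\calo$ be the ideal of $y$, and let $\mathfrak a$ be the ideal of the orbit $Ky$. The $K$-stable subsector $\mathfrak a\widetilde M$ is proper, so it is zero. Conversely, the annihilator of $\widetilde M$ in $\calo$ is $K$-stable and lies in $\mathfrak m_y$. It therefore equals $\mathfrak a$. Put $R=\calo/\mathfrak a\subset\C[K/\Gamma]$.

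Choose a finitely generated $K$-stable subalgebra $R_0\subset R$ on which $y$ has stabilizer $\Gamma$. The orbit $K/\Gamma$ is dense, and hence open, in $\Spec R_0$. Let $I\subset R_0$ be the ideal of its complement. For $f\in I$, both $(R_0)_f$ and $R_f$ equal the ring of functions on the affine open set $\{f\ne0\}$ of $K/\Gamma$. So $Ky$ is open and dense in $\Spec R$. In particular, $\mathfrak a$ determines the orbit.

Equivariant quasi-coherent sheaves on $K/\Gamma$ are equivalent to rational $\Gamma$-modules, by taking the fibre at $y$. For equivariant sectors $E$ killed by $\mathfrak a$, this has the following consequences. The functor $E\mapsto E_y=E/\mathfrak m_yE$ is exact, and it takes values in $\Gamma$-equivariant $g$-twisted modules. The natural map $E\to\Ind E_y$ becomes bijective when any $f\in I$ is inverted. Finally, $(\Ind N)_y=N$ for every equivariant twisted module $N$.

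Put $N=\widetilde M_y$. This is nonzero because it maps onto $N_1$. If $N'$ is a proper $\Gamma$-stable submodule of $N$, then the map $\widetilde M\to\Ind(N/N')$ is nonzero, and hence injective. Taking fibres gives $N'=0$. So $N$ is simple and $\widetilde M\subset\Ind N$.

We show that this inclusion is an equality. Since $I\widetilde M\neq0$, we have $I\widetilde M=\widetilde M$. Let $v\in\Ind N$. Then $I^kv\subset\widetilde M$ for some $k$; let $f_1,\dots,f_r$ generate $I^k$. Choose an algebra $W$ of operators on $\Ind N$, generated by $R_0$, the entries of the monodromy, finitely many further elements of $R$ and finitely many coefficients of fields, such that
\[
m\in IWm,\qquad f_iv\in Wm\quad(1\le i\le r).
\]
By (\ref{heis}), $W$ has a filtration whose associated graded algebra is commutative and finitely generated. So $W$ is Noetherian, and $I$ is central in it.

The $f_i$ have no common zero on $K/\Gamma$, so multiplication by them embeds $Wv$ in $(Wm)^r$. Since $IWm=Wm$, the Artin--Rees lemma for centrally generated ideals gives $Wv=I^kWv\subset Wm$. Thus $\widetilde M=\Ind N$, and $M=N^\Gamma$.

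If $M$ also arises from a triple $(x',g',N')$, then $\Ind N'\simeq\widetilde M$ by Theorem \ref{equivalence}. Comparing annihilators shows that $(x',g')$ is conjugate to $y$. After conjugation, comparing fibres gives $N'\simeq N$. This proves (i) and (ii).

For (iii), define $R$ and $I$ from $y=(x,g)$ as above. Every maximal ideal of $R$ is a complex point, because $R$ has countable dimension. If the orbit is closed, it follows that $IR=R$. Then $E=\Ind E_y$ for every equivariant sector $E$ killed by $\mathfrak a$. So $\Ind N$ is simple whenever $N$ is, and Theorem \ref{equivalence} shows that $N^\Gamma$ is irreducible. The last assertion holds because semisimple conjugacy classes of a reductive group are closed.
\end{proof}

\begin{remark}
Let $G=\{1,\theta\}$, and let $M\subset N_1$ be irreducible admissible, with $0\ne m\in M(0)$. For $\alpha>0$, the operator $a_\alpha^2$ is a coefficient of $\Delta^{-1}P_{a\otimes a}$ of negative degree, so it kills $m$. Hence $N_1$ has a nonzero vector killed by all $a_\alpha$ with $\alpha>0$. It follows that $N_1$ is $M(1,\lambda)$ or $\calh(\theta)$, and we recover the list of \cite{DN2}.
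\end{remark}

\subsection{The role of reductivity}

\begin{theorem}\label{reductive}
For any subgroup $G$ of $O(\frakh)$, the following are equivalent.

\noindent
{\rm(i)} Every irreducible admissible $\calh^G$-module embeds in the restriction of an irreducible $g$-twisted $\calh$-module with $g\in\hat G$.

\noindent
{\rm(ii)} Every irreducible ordinary $\calh^G$-module is a subquotient of the restriction of a $g$-twisted $\calh$-module with $g\in\hat G$.

\noindent
{\rm(iii)} The group $\hat G$ is reductive.
\end{theorem}
\begin{proof}
If (iii) holds, then $X=Kx_0$, and (i) follows from Theorem \ref{main}. Clearly (i) implies (ii). We suppose that $\hat G$ is not reductive and show that (ii) fails.

Let $T$ be a maximal torus of $\hat G$, and let $e\ne0$ be a $T$-weight vector in the Lie algebra of the unipotent radical of $\hat G$. There is an $\mathfrak{sl}_2$-triple $(e,\eta,f)$ in $\Lie K$ with $\eta$ fixed by $T$. Indeed, take a Jacobson--Morozov triple, replace its middle element by its component of $T$-weight zero, and apply Morozov's lemma. Let $\gamma:\C^\times\to K$ have derivative $\eta$, and put $T'=T\gamma(\C^\times)$.

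Since $e$ kills $\calh^G$, every vector of $\calh^G$ is a sum of $\eta$-eigenvectors with nonnegative eigenvalues. So
\[
\varepsilon(v)=\lim_{\lambda\to0}\gamma(\lambda)v
\]
defines a homomorphism $\calh^G\to\calh^{T'}$, which is the identity on $\calh^K$. If $T'=T$, then both $e$ and $\eta$ kill $\calh^G$, and hence so does $f$. In that case $f\in\Lie\hat G$, and $\eta=[e,f]$ lies in the Lie algebra of the unipotent radical, which is absurd. Thus $\dim T'>\dim T$.

Choose $g$ in the maximal compact subgroup of $T'$ whose eigenvalues on $\frakh$ generate a group of rank $\dim T'$. Consider the $g$-twisted Fock module generated by a vector $v$ with $a_\alpha v=0$ for $\alpha\ge0$. The operator $L(0)$ is diagonalizable on it with finite dimensional eigenspaces, and $v$ spans the lowest one. The $\calh^G$-module generated by $v$ through $\varepsilon$ therefore has an irreducible ordinary quotient $M$ in which $v\ne0$.

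By (\ref{heis}), with $\zeta=z_2/z_1$, the part of $P_\kappa v$ of total degree zero is
\[
\frac{(1-\zeta)^2}{\zeta}\sum_{\alpha>0}\alpha(\dim E_\alpha)\zeta^\alpha\,v=\sum_{0<\alpha\le1}(\dim E_\alpha)\bigl(\alpha\zeta^{\alpha-1}+(1-\alpha)\zeta^\alpha\bigr)v.
\]
So every eigenvalue of $g$ has the form $e^{2\pi\sqrt{-1}\beta}$ for an exponent $\beta$ that occurs in $Q_\kappa$ on $M$.

On a subquotient of a $g'$-twisted module, all these numbers $e^{2\pi\sqrt{-1}\beta}$ are eigenvalues of $g'$. If $g'\in\hat G$, then the semisimple part of some power of $g'$ is conjugate into $T$. The eigenvalues of $g'$ therefore generate a group of rank at most $\dim T$. So $M$ is not such a subquotient.
\end{proof}

\subsection{Ordinary modules}

In this subsection $G$ is reductive, with identity component $G^\circ$, Lie algebra $\frakg$ and maximal torus $T$. The nonzero weights of $T$ on $\frakh$, counted with multiplicity, can be written $\pm\mu_1,\dots,\pm\mu_k$. Since $T$ acts faithfully, we have $k\ge\dim T$. The condition
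\begin{equation}\label{rank}
\dim\frakh=\dim\frakh^T+2\dim T
\end{equation}
says that $\mu_1,\dots,\mu_k$ are linearly independent.

\begin{proposition}\label{necessary}
If {\rm(\ref{rank})} fails, then $\calh^G$ has an irreducible admissible module which is not ordinary.
\end{proposition}
\begin{proof}
Choose $\xi\in\Lie T$ such that $g=e^{-2\pi\sqrt{-1}\xi}$ generates a Zariski dense subgroup of $T$. The centralizer $\Gamma$ of $g$ in $G$ has identity component $T$. The $g$-twisted modes are the $a_{\mu(\xi)+j}$, where $a$ has weight $\mu$ and $j\in\Z$.

The modes with $j=0$ and $\mu\ne0$ generate a Weyl algebra in variables $y_1,\dots,y_k$ of weights $\mu_1,\dots,\mu_k$. The space
\[
\Omega=(y_1\cdots y_k)^{1/2}\,\C[y_1^{\pm1},\dots,y_k^{\pm1}]
\]
is an irreducible module for it. We make $\Omega$ equivariant for $T$ by declaring $(y_1\cdots y_k)^{1/2}$ invariant. Since $k>\dim T$, the space $\Omega^T$ is infinite dimensional.

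Let the remaining modes with $j\ge0$ kill $\Omega$, and let $N$ be the induced twisted module. It is irreducible and $T$-equivariant. Grade it by giving $\Omega$ degree zero and $a_{\mu(\xi)+j}$ degree $-j$, and let $D$ be the degree operator. Then $L(0)-D+\xi$ commutes with all modes, so it is a scalar. Hence $L(0)$ is diagonalizable and bounded below on $N^T$, and its eigenspace $\Omega^T$ is infinite dimensional.

Inducing the equivariant structure from $T$ to $\Gamma$ gives a $\Gamma$-equivariant twisted module of finite length whose space of invariants is $N^T$. By Theorem \ref{main} (iii), $N^T$ has finite length over $\calh^G$. Its composition factors are admissible, and one of them has an infinite dimensional weight space.
\end{proof}

For the converse we regard $\calh$ as a polynomial ring in the $h_i(-n)$. We write $uv$ for the product in this ring, and call the polynomial degree the \textit{length}. Let $\frakh'$ be the orthogonal complement of $\frakh^\frakg$, and let $\call$ be spanned by the vectors
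\[
a(-n)\unit\quad(a\in\frakh^\frakg),\qquad\sum_i(\sigma h_i)(-n)h_i(-n')\unit\quad(\sigma\in\End_\frakg\frakh'),
\]
where $n,n'\ge1$ and $\sigma$ is extended by zero on $\frakh^\frakg$. The space $\call$ is $G$-stable and lies in $\calh^{G^\circ}$.

\begin{lemma}\label{classical}
Assume {\rm(\ref{rank})}. Then $\End_\frakg\frakh'$ is commutative. There is an $n_0\ge2$ such that every element of $\calh^{G^\circ}$ which is homogeneous of length greater than $n_0$ is a sum of products $uv$, with $v\in\calh^{G^\circ}$ and with $u\in\calh^G$ of positive length. The same holds with $u\in\call$ instead of $u\in\calh^G$.
\end{lemma}
\begin{proof}
Every irreducible constituent of $\frakh'$ has a nonzero weight, and these weights have multiplicity one. So $\frakh'$ is multiplicity free, which proves the first assertion. It is an orthogonal sum of submodules $V_j$, each of which is either irreducible or of the form $W_j\oplus W_j^*$ with $W_j$ irreducible and isotropic.

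Since the $\mu_i$ are independent, $\Lie T$ splits along the $V_j$, and each root space of $\frakg$ lies in a single $\mathfrak{so}(V_j)$. Thus $\frakg=\bigoplus_j\frakg_j$ with $\frakg_j\subset\mathfrak{so}(V_j)$. The roots are among the weights $\pm\mu_a\pm\mu_b$ $(a\ne b)$ and $\pm\mu_a$ of $\mathfrak{so}(\frakh)$.

Recall that the vertices of the weight polytope of an irreducible module are conjugate under the Weyl group, and that each edge is parallel to a root. For $W_j$ the polytope is a simplex, and zero cannot be a weight since it would be a vertex. All differences of distinct weights are then roots, so $\frakg_j=\mathfrak{gl}(W_j)$. For an irreducible $V_j$ the polytope is a cross-polytope, so all the corresponding $\pm\mu_a\pm\mu_b$ are roots. Then $\frakg_j$ has type $D$ or $B$ and $V_j$ is its vector representation, so $\frakg_j=\mathfrak{so}(V_j)$.

Let $G_1$ be the product of the corresponding groups $GL(W_j)$ and $O(V_j)$. Its identity component is $G^\circ$. By the first fundamental theorems of invariant theory, $\call$ generates the ring $\calh^{G_1}$. By Weyl's polarization theorem, the ring $\calh^{G^\circ}$ is generated by elements of bounded length (see \cite{We} for both results).

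Now use Noether's bound: if a group of order $n$ acts on this graded ring, then a product of $n$ elements of positive length lies in the ideal generated by the invariants of positive length. Applying it to $G/G^\circ$ and to $G_1/G^\circ$ finishes the proof.
\end{proof}

\begin{proposition}\label{sufficient}
If {\rm(\ref{rank})} holds, then every irreducible admissible $\calh^G$-module is ordinary.
\end{proposition}
\begin{proof}
By Theorem \ref{reductive}, such a module $M$ lies in an irreducible $g$-twisted module $N_1$ with $g\in G$. The element $g$ has finite order on $\calh^{G^\circ}$, so $N_1$ is a weak $g$-twisted $\calh^{G^\circ}$-module in the sense of \cite{DLM}. For homogeneous $g$-eigenvectors $u,v\in\calh^{G^\circ}$, the twisted Jacobi identity gives
\begin{equation}\label{normal}
(uv)_n\equiv\sum_{i<p}u_iv_{n-1-i}+\sum_{i\ge p}v_{n-1-i}u_i
\end{equation}
modulo modes of elements of $\calh^{G^\circ}$ of smaller length. The dividing index $p$ may be chosen freely.

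Fix $0\ne m\in M(0)$, and let $M'$ be the $\calh^{G^\circ}$-submodule of $N_1$ generated by $m$. It is spanned by the vectors $v_nm$ and is graded by $L(0)$. By (\ref{YP}), the modes of elements of length at most $n_0$ are obtained from the homogeneous components of finitely many series $P_t$. So those of sufficiently negative degree kill $m$. For longer elements use Lemma \ref{classical} with $u\in\calh^G$, and divide (\ref{normal}) so that the second sum contains exactly the $u_i$ of negative degree. These $u_i$ kill $m$. Induction on the length now shows that the grading of $M'$ is bounded below.

Lemma \ref{uniform} therefore applies to all vectors of a given graded piece of $M'$ at once. On that piece, each homogeneous component of $P_t$ involves only finitely many monomials. We obtain the following.

\medskip\noindent
$(*)$ On each graded piece of $M'$, the modes of a fixed degree of elements of $\calh^{G^\circ}$ of length at most $n_0$ span a finite dimensional space of operators.
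\medskip

Let $M''$ be an irreducible quotient of $M'$. Then $M$ embeds in $M''$. The lowest graded piece $\Omega$ of $M''$ is a simple module for the algebra $B$ formed by the modes of degree zero acting on $\Omega$ \cite{DLM}. Let $Z\subset B$ be generated by the modes of degree zero of elements of $\call$.

We claim that $Z$ is commutative. Only the $g$-fixed elements of $\call$ contribute, so in the definition of $\call$ we may assume that $ga=a$ and $g\sigma=\sigma g$. The modes $a_0$ are central by (\ref{heis}). The other generators are locally finite linear combinations of operators
\[
\sum_i(\sigma\nu^je_i)_\alpha(f_i)_{-\alpha},
\]
where $e_i$ and $f_i$ are dual bases of $E_\alpha$ and $E_{-\alpha}$. By (\ref{heis}), the commutators of these operators are given by commutators in the algebra generated by $\nu$, the $\sigma$ and their transposes. That algebra is commutative, and the claim follows.

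On $\Omega$, formula (\ref{normal}) says that the mode of degree zero of $uv$ is the product of those of $u$ and $v$, modulo modes of shorter elements. By Lemma \ref{classical} with $u\in\call$ and by $(*)$, $B$ is therefore a finitely generated left $Z$-module. Right multiplication embeds $B^{\mathrm{op}}$ in $\End_ZB$, which is a quotient of a subalgebra of a matrix algebra over $Z$. So $B$ satisfies a polynomial identity. Since $B$ is dense in $\End_\C\Omega$, the space $\Omega$ is finite dimensional.

Finally, use (\ref{normal}) with $u\in\call$, dividing it so that the first sum contains exactly the $u_i$ of positive degree. By induction on the length, each graded piece of $M''$ is spanned by vectors of two kinds. The first are modes of elements of length at most $n_0$ applied to $\Omega$. The second are modes of positive degree of elements of $\call$ applied to lower pieces. By $(*)$ and induction on the degree, all graded pieces of $M''$ are finite dimensional. Hence $M$ is ordinary.
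\end{proof}

Propositions \ref{necessary} and \ref{sufficient} together give our last result.

\begin{theorem}\label{ordinary}
Let $G\subset O(\frakh)$ be a reductive group with maximal torus $T$. Every irreducible admissible $\calh^G$-module is ordinary if and only if $\dim\frakh=\dim\frakh^T+2\dim T$.
\end{theorem}

\end{document}
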